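\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\pp}{\partial}
\newcommand{\db}{\bar\partial}
\newcommand{\nn}{\nabla}
\newcommand{\la}{\lambda}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\ee}{{\mathbf e}_3}
\newcommand{\df}{\mathfrak d}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\tO}{\widetilde O}
\newcommand{\jy}{\langle y\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
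\numberwithin{equation}{section}

\title[Blow-up along knots for the harmonic map flow]{Blow-up along knots and codimension two submanifolds for the harmonic map flow into $S^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct solutions of the harmonic map flow
\[
u_t=\Delta u+|\nn u|^2u,\qquad u:\Omega\times(-T,0)\to S^2,\quad \Omega\subset\R^n,\ n\ge3,
\]
that blow up on submanifolds of codimension two with no symmetry. Every closed orientable real-analytic submanifold $\Gamma$ of codimension two is the exact blow-up set of a solution defined in a neighborhood $\Omega$ of $\Gamma$, and
\[
|\nn u(\cdot,t)|^2dx\rightharpoonup 8\pi\,\mathcal H^{n-2}|_\Gamma\quad\text{as }t\to0 .
\]
If $\Gamma$ is the final slice of a smooth mean curvature flow, $\Omega$ can be any bounded domain containing $\Gamma$. In particular, every knot and link type occurs as a blow-up set in the unit ball of $\R^3$. The boundary values depend smoothly on time and tend to a constant. The same sets are singular sets of harmonic map flows between closed manifolds. The proof combines inner-outer gluing with a Carleman estimate.
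\end{abstract}

\maketitle

\section{Introduction and main results}

Let $\Omega\subset\R^n$ be a bounded open set with smooth boundary. The harmonic map flow from $\Omega$ into the unit sphere $S^2\subset\R^3$ is the problem
\begin{equation}\label{hmf}
\left\{\begin{aligned}
u_t&=\Delta u+|\nn u|^2u&&\text{in }\Omega\times(-T,0),\\
u&=u_b&&\text{on }\pp\Omega\times(-T,0),\\
u(\cdot,-T)&=u_0&&\text{in }\Omega .
\end{aligned}\right.
\end{equation}
Smooth compatible data determine a unique smooth solution for a short time \cite{ES,Chang}. We always place the first singular time at $t=0$. The \emph{blow-up set} consists of the points near which $\nn u$ is unbounded as $t\uparrow0$.

For $n=2$ this set is finite, and a harmonic sphere bubbles off at each of its points \cite{Struwe}. The basic bubble is
\[
W(w)=\frac1{1+|w|^2}\begin{pmatrix}2w\\|w|^2-1\end{pmatrix},\quad w\in\C,\qquad W(\infty)=\ee,\qquad\int_{\R^2}|\nn W|^2=8\pi .
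\]
Chang, Ding and Ye \cite{CDY} proved that corotational solutions can blow up. The generic rate was predicted in \cite{BHK} and realized by Rapha\"el and Schweyer \cite{RS}. D\'avila, del Pino and Wei \cite{DPW} showed that any finite subset of any planar domain is a blow-up set.

For $n\ge3$, the blow-up set has dimension at most $n-2$, by the partial regularity theory of Chen--Struwe \cite{CS} and Cheng \cite{Cheng}. Lin and Wang \cite{LW} related the concentration of energy to mean curvature flow in codimension two. Blow-up was proved to occur in \cite{CG,CD,Gro}, by arguments that do not identify the singular set. The first example of maximal dimension is due to D\'avila, del Pino, Pesce and Wei \cite{DPPW}. It blows up on a round circle in an axially symmetric domain of $\R^3$. These authors raise the problem of removing the symmetry and obtaining other blow-up sets.

The difficulty is that all points of the set must become singular at the same instant. This amounts to infinitely many conditions, which a symmetry reduces to finitely many. Recent constructions of singular rings and tubes for other parabolic equations also reduce the dimension by symmetry \cite{BDPM,HNS,PMWZ}. For wave equations, general blow-up sets can be obtained by solving backwards from the singularity \cite{Kich,CMZ}, but this is not possible for \eqref{hmf}.

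In this paper we show that no symmetry is needed. Throughout, $n\ge3$, and submanifolds are closed, embedded, orientable and of codimension two, but not necessarily connected. Their normal bundles have zero Euler class \cite[\S11]{MS} and are therefore trivial. Given a smooth family $(\Gamma_t)_{-T\le t\le0}$ in $\Omega$, a smooth orthonormal normal frame defines a complex normal coordinate $z$ near $\Gamma_t$. We say that a smooth solution $u:\bar\Omega\times[-T,0)\to S^2$ of \eqref{hmf} \emph{bubbles along $\Gamma_t$ with exponent $K$} if, with
\[
\la(t)=e^{-K/|t|},
\]
the following hold.
\begin{enumerate}
\item[(B1)] $u$ is smooth up to $t=0$ on $\bar\Omega\setminus\Gamma_0$, and $u-\ee$ vanishes there to infinite order at $t=0$.
\item[(B2)] $|u-W(z/\la)|+\la|\nn(u-W(z/\la))|\to0$ as $t\uparrow0$, uniformly in a fixed neighborhood of $\Gamma_0$.
\item[(B3)] $|\nn u(\cdot,t)|^2dx\rightharpoonup8\pi\,\mathcal H^{n-2}|_{\Gamma_0}$ as $t\uparrow0$.
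\end{enumerate}
The blow-up set of such a solution is exactly $\Gamma_0$.

\begin{theorem}\label{t1}
Let $\Gamma\subset\R^n$ be a closed orientable real-analytic submanifold of codimension two, and let $\Omega$ be a sufficiently thin tubular neighborhood of $\Gamma$. Then there exist $K,T>0$, a smooth family $\Gamma_t$ with $\Gamma_0=\Gamma$, and smooth data $u_0,u_b$ such that the solution of \eqref{hmf} bubbles along $\Gamma_t$ with exponent $K$.
\end{theorem}

Thus every ellipse and every analytic knot in $\R^3$ is a blow-up set. For a dense class of submanifolds there is no restriction on the domain.

\begin{theorem}\label{t2}
Let $(\Gamma_t)_{-t_1\le t\le0}$, $t_1>0$, be a smooth mean curvature flow of closed orientable submanifolds of codimension two in $\R^n$. Let $\Omega$ be any smooth bounded domain containing $\Gamma_0$. For every sufficiently large $K$ there exist $T>0$ and smooth data $u_0,u_b$ such that the solution of \eqref{hmf} bubbles along $\Gamma_t$ with exponent $K$.
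\end{theorem}

Any smooth submanifold can be moved by mean curvature for a short time. Hence, \emph{in any bounded domain, the blow-up sets are $C^\infty$-dense among closed orientable submanifolds of codimension two}. In particular every isotopy class occurs.

The boundary values in these theorems depend on time. By (B1) they are smooth up to $t=0$, and after decreasing $T$ they are as close to $\ee$ as we wish in any $C^k$ norm. We do not know whether one can take $u_b\equiv\ee$, as \cite{DPPW} does for the circle. The boundary can be removed altogether if the target is enlarged.

\begin{theorem}\label{t3}
Let $\Gamma$ be as in Theorem \ref{t1}, or $\Gamma=\Gamma_0$ as in Theorem \ref{t2}, and regard it as a subset of a large flat cubical torus $\T^n$. There are smooth metrics $\mathbf g$ on $S^2\times\T^{2n}$, arbitrarily $C^\infty$-close to the product metric, and smooth maps $\T^n\to(S^2\times\T^{2n},\mathbf g)$ whose harmonic map flow blows up in finite time exactly on $\Gamma$.
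\end{theorem}

To our knowledge these are the first examples in which the blow-up set of a harmonic map flow is shown to be a positive-dimensional submanifold without symmetry.

The proof uses an inner-outer decomposition, as in \cite{DPW,DPPW}. In those papers the scale and center of the bubble are found from reduced equations. Here we prescribe them at main order and look for an outer field that produces this motion. This point of view comes from the flatness approach to null controllability \cite{MRR}. Blow-up has been produced by controls in \cite{LZ,LBS} for scalar heat equations, and by Xiang \cite{Xiang} for the corotational flow on the disk.

The main step is to invert the linearized operator on functions that decay like $\la$. In a tube of radius proportional to $|t|$ around $\Gamma_t$, we stabilize it by artificial sources supported away from the core of the bubble. We then remove these sources by adding a solution of the heat equation that is very small near the core. This solution comes from a Carleman estimate in the style of Fursikov and Imanuvilov \cite{FI}. It is much larger than $\la$ far from $\Gamma_t$, but still small enough for the nonlinear terms to be negligible. Theorem \ref{t3} follows by absorbing a cut-off error into the target metric. Metrics adapted to a given singular behavior were used by Topping \cite{Top} for the two-dimensional flow; see also \cite{Tsi} for mean curvature flow.

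\section{The problem near a moving submanifold}

We write $\tau=-t$, $\Box=\Delta-\pp_t$ and $S(u)=\Box u+|\nn u|^2u$. We fix a smooth $\chi:[0,\infty)\to[0,1]$ with $\chi=1$ on $[0,\frac12]$ and $\chi=0$ on $[\frac34,\infty)$, and we write $\chi(y)=\chi(|y|)$.

\subsection*{Coordinates}
Let $\xi(\cdot,t):\Sigma\to\R^n$ parametrize $\Gamma_t$, with normal frame $\nu_1,\nu_2$ and mean curvature vector $H$. The \emph{defect} of the family is $\df=\xi_t^\perp-H$. Near $\Gamma_t$ we write
\[
x=\xi(s,t)+z_1\nu_1+z_2\nu_2,\qquad z=z_1+iz_2=re^{i\theta}.
\]
The fields $D_i=\pp_{s_i}-\varpi_i\pp_\theta$, where $\varpi_i=\pp_{s_i}\nu_1\cdot\nu_2$, are orthogonal to the normal planes. Let $g_{ij}(s,z,t)$ be their Gram matrix. At $z=0$ we have $\nn_z\log\sqrt{\det g}=-H$. Therefore
\begin{equation}\label{box}
\begin{aligned}
\Box&=\Delta_z-\pp_t+g^{ij}D_iD_j+p^iD_i+(\mathbf b+\df)\cdot\nn_z,\\
\nn F\cdot\nn G&=\nn_zF\cdot\nn_zG+g^{ij}D_iF\,D_jG ,
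\end{aligned}
\end{equation}
where $g^{ij},p^i,\mathbf b$ are smooth in $(s,z,t)$ up to $t=0$, and $\mathbf b(s,0,t)=0$.

For $u=W(w)$, the equation $S(u)=0$ reads
\begin{equation}\label{stereo}
\Box w-\frac{2\bar w\,\nn w\cdot\nn w}{1+|w|^2}=0,
\end{equation}
and it has the same form in the chart $1/w$. If $w=P/\la$, then $S(u)=dW_w(\cE(P)/\la)$, where
\begin{equation}\label{EP}
\cE(P)=\Box P-\mu P-\frac{2\bar P\,\nn P\cdot\nn P}{\la^2+|P|^2},\qquad \mu=-\frac{\la_t}{\la}=\frac K{\tau^2}.
\end{equation}

\subsection*{The general statement}
Let $\Omega_*\supset\Gamma_0$ be bounded and open. A function $\eta(x,t)$, defined for $x\in\bar\Omega_*$ and small $\tau\ge0$, is \emph{admissible} if $\eta=r$ in a fixed neighborhood of $\Gamma_0$, and if off $\Gamma_t$ it is smooth and positive with $\nn\eta\ne0$. All three theorems will follow from the next result.

\begin{prop}\label{main}
Given $\Gamma_t$, $\Omega_*$ and an admissible $\eta$, there are positive constants $\kappa,a_0,M$ with the following property. Let $\beta>0$, $K=\kappa/\beta^2$, $a=a_0+\beta$, and let $\Omega$ be open with $\Gamma_0\subset\Omega\Subset\Omega_*$. Assume that
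\begin{gather}
|\pp_{s,t}^\alpha\df|\le C_\alpha e^{-3K/\tau}\quad\text{for all }\alpha,\label{H1}\\
4M\beta\,(e^{a\bar\eta}-1)<\kappa a,\qquad\text{where }\bar\eta=\max_{\bar\Omega}\eta(\cdot,0).\label{H2}
\end{gather}
Then for small $T$ there is a solution in $\bar\Omega\times[-T,0)$ that bubbles along $\Gamma_t$ with exponent $K$.
\end{prop}

\subsection*{Scales and norms}
We work with $0<\tau<\tau_0$. The number $\tau_0$ is chosen last, and $o(1)$ refers to $\tau_0\to0$ with all other parameters fixed. We set
\begin{gather*}
h=\beta\tau,\qquad y=\frac zh,\qquad\ve=\frac\la h,\qquad L=\log\frac1\ve,\qquad\sigma=\ve\tau^N,\\
\rho=(\ve^2+|y|^2)^{1/2},\qquad\jy=(1+\eta^2/h^2)^{1/2},
\end{gather*}
where $N$ is a large integer. Far from $\Gamma_t$, $|y|$ means $\eta/h$. We modify $\rho$ smoothly for $|y|\ge4$ so that it is constant for $|y|\ge5$. A dot denotes the derivative at fixed $(s,y)$ with respect to $\hat t=1/(\beta^2\tau)$, so that $d\hat t=dt/h^2$. Then
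\begin{equation}\label{scales}
\mu h^2=\kappa,\qquad\dot\ve/\ve=-\kappa+\beta h,\qquad \dot h/h=-\beta h,\qquad h^2L=o(1).
\end{equation}
The outer solution will be measured with the weight
\[
\Theta=\frac{M}{ah}\big(e^{ah\jy}-1\big).
\]
We have $\Theta\ge M\jy$ everywhere, and $\Theta=M\jy+o(1)$ for $|y|\le4$. By \eqref{H2} we can fix smooth open sets $\Omega\Subset\Omega_1\Subset\Omega_2\Subset\Omega_*$ such that
\begin{equation}\label{Theta}
e^\Theta\le\ve^{-1/4}\quad\text{in }\Omega_2\text{ for small }\tau.
\end{equation}

The \emph{unit derivatives} are $\pp_{\hat t},h\pp_s,\rho\pp_y$ for $|y|\le4$, and $h^2\pp_t,h\pp_x$ for $|y|\ge1$. Here $\pp_s$ runs over a finite family of vector fields spanning $T\Sigma$. The two systems are uniformly equivalent on any fixed annulus in $y$. Let $\|F\|_k$ be the $L^2$ norm of all unit derivatives of $F$ of order at most $k$, over $\Omega_1\times(-\tau_0,0)$ or an indicated part of it, for the measure
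\[
\rho^{-2}h^{-n-2}\,dx\,dt .
\]
Near $\Gamma_t$ this measure is comparable to $\rho^{-2}dy\;h^{2-n}ds\,d\hat t$. For functions of $(s,t)$ we define $|F|_k$ in the same way, with the measure $h^{2-n}ds\,d\hat t$. We fix $m=n+4$. Space-time is covered, with bounded overlap, by cells which rescale to unit cubes and on which these norms become the usual Sobolev norms. Hence $\|\cdot\|_m$ and $|\cdot|_m$ are algebra norms and control two unit derivatives in $L^\infty$, with uniform constants.

We use the following notation for a positive weight $w$.
\begin{itemize}
\item $F=O(w)$ means that $F$ and each of its unit derivatives are bounded by a constant times $w$. The constants may depend on all parameters except $\tau_0$. When $w$ displays a factor $\kappa$, they depend only on the family $\Gamma_t$.
\item $F=\tO(w)$ means that $F=O(\tau^{-C}w)$ with an exponent $C$ \emph{independent of $N$}. In such bounds $\la$ and $\ve$ are interchangeable.
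\item $F\prec w$ means that $\|\tau^CF/w\|_m\le1$ for small $\tau_0$, again with $C$ independent of $N$.
\end{itemize}
A fixed power of $\tau$ is integrable for our measures, so $F=\tO(w)$ implies $F\prec w$. Bounds of the form $\prec$ can be multiplied. If $F\prec\tau^N$, $N$ is large and $G$ is smooth with $G(0)=0$, then $G(F)\prec\tau^N$. If also $G'(0)=0$, then $G(F)\prec\tau^{2N}$. Finally, the constants implied by $\lesssim$ do not depend on $\kappa,a_0,M,\beta,N,\tau_0$.

\section{The linearization around the bubble}

Let $U$ be a map into $S^2$ and $\Pi$ the orthogonal projection onto $U^\perp$. On fields $\vp\perp U$ we consider the operator
\[
\cL_U\vp=-\Pi\,\Box\vp-|\nn U|^2\vp .
\]
Let $U'$ be a second map into $S^2$, $V=U-U'$ and $\vp\perp U'$. We have $\Pi\vp=\vp-(\vp\cdot V)U$, $\Pi U'=-\Pi V$ and $\Box(U'\cdot\vp)=0$. These give
\begin{equation}\label{compare}
\begin{aligned}
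\cL_U(\Pi\vp)-\Pi\cL_{U'}\vp={}&-\big(2\nn U'\cdot\nn\vp+S(U')\cdot\vp\big)\Pi V+2\nn(\vp\cdot V)\cdot\nn U\\
&+(\vp\cdot V)S(U)-\big(|\nn U|^2-|\nn U'|^2\big)\Pi\vp .
\end{aligned}
\end{equation}

Let $U_0=W(y/\ve)$ and $E_i=\pp_{y_i}U_0/|\pp_{y_i}U_0|$. We identify a complex function $\phi$ with the field $\Re\phi\,E_1+\Im\phi\,E_2\perp U_0$. We write $\phi_{\rm ev},\phi_{\rm odd}$ for its even and odd parts in $y$. A function $f(|y|)e^{ij\theta}$ is said to be in \emph{mode $j$}, and $\phi_{\rm rad}$ is the mode $0$ part of $\phi$.

We call an $\R^3$-valued function \emph{symmetric} if $F(-y)=\operatorname{diag}(-1,-1,1)F(y)$. The map $U_0$ is symmetric, and a field $\phi\perp U_0$ is symmetric exactly when $\phi$ is odd. Consider an expression formed from symmetric maps and fields by inner products and contracted $y$-derivatives. If it is linear in the field, it preserves parity. If it is bilinear, it sends two fields of equal parity to an odd one.

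Keeping only the terms $\Delta_z$ and $\nn_z\cdot\nn_z$ in \eqref{EP} and linearizing at $P=z$, we obtain $-A_\la$, where
\[
A_\la=-\Delta_z+\frac{8\bar z}{\la^2+r^2}\,\pp_{\bar z}=-4(\la^2+r^2)^2\,\pp_z\,(\la^2+r^2)^{-2}\,\pp_{\bar z}.
\]
Write $\db=\pp_{\bar y}$. In the frame $E_1,E_2$, the corresponding part of $h^2\cL_{U_0}$ is
\[
\cA\phi=\rho^{-2}A_\ve(\rho^2\phi)=4\cD^*\cD\phi,\qquad\cD\phi=\rho^{-2}\db(\rho^2\phi).
\]
This is the usual factorization of the Jacobi operator of a holomorphic map. The kernel of $\cD$ contains
\[
Z_0=\rho^{-2},\qquad Z_1=y\rho^{-2}.
\]
Complex multiples of $Z_0$ generate translations. Those of $Z_1$ generate dilations and rotations. We define the moments and the core coefficients
\[
I_j(\phi)=\int\chi\,\phi\,\bar Z_j\,dy,\qquad c_j(v)=\frac{\int\chi(y/\ve)\,v\,\bar y^j\,dy}{\int\chi(y/\ve)\,|y|^{2j}\,dy}.
\]
In the rest of this section, $\rho=(\ve^2+|y|^2)^{1/2}$ on all of $\R^2$. The norm $\|\cdot\|$ without subscript is always that of $L^2(dy)$.

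\begin{lemma}\label{hardy}
Let $|q|\le3$ and $0<\gamma\le1$. Let $v\in H^1(\R^2)$ have compact support and contain only modes $j$ with $|j-q|\ge\gamma$. Then
\[
\Big\|\rho^{-q-1}\Big(v-\sum_{0\le j<q}c_j(v)y^j\Big)\Big\|\lesssim\gamma^{-1}\|\rho^{-q}\db v\| .
\]
\end{lemma}

\begin{proof}
By scaling we may take $\ve=1$. In mode $j$ we have $2|\db(fe^{ij\theta})|=|r^j(r^{-j}f)'|$, with $r=|y|$. Hardy's inequality gives
\[
\int_1^\infty|f|^2r^{-2q-1}dr\le\frac1{(j-q)^2}\int_1^\infty|r^j(r^{-j}f)'|^2r^{-2q+1}dr
\]
if $j>q$ and $f$ has bounded support, or if $j<q$ and $f(1)=0$. For the sum of the modes $j>q$, this is the claim on $|y|\ge1$. The interior estimate for $\db$ extends it to $B_1$.

Let $v_-$ be the sum of the modes $j<q$. Subtracting the Cauchy transform of $1_{B_2}\db v$, we see that $v$ is within $C\|\db v\|_{L^2(B_2)}$ of a holomorphic function in $L^2(B_2)$. The modes $j<q$ of a holomorphic function form a polynomial, which the bounded projection $\sum_{0\le j<q}c_j(\cdot)y^j$ reproduces. So $\tilde v=v_--\sum_{0\le j<q}c_j(v)y^j$ satisfies $\|\tilde v\|_{L^2(B_2)}\lesssim\|\db v\|_{L^2(B_2)}$. Now apply Hardy's inequality to $(1-\chi(y/2))\tilde v$.
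\end{proof}

For $\phi\in H_0^1(B_1)$, extended by zero, we put
\begin{gather*}
[\phi]_1=\|\cD\phi\|+|I_0(\phi)|+|I_1(\phi)|,\qquad[\phi]_2=[\phi]_1+\|\cA\phi\|_{L^2(B_1)},\\
\mathfrak c(\phi)=c_1(\rho^2\phi),\qquad\phi^\flat=\phi-\mathfrak c(\phi)Z_1 .
\end{gather*}
By the Cauchy--Schwarz inequality, $|\mathfrak c(\phi)|\lesssim\|\phi\|_{L^2(B_\ve)}$.

\begin{lemma}\label{coer}
Let $0<b\le\frac14$ and $L\ge1/b$. With absolute constants,
\begin{gather}
\|\phi\|+\|\rho\nn\phi\|\lesssim[\phi]_1,\qquad\|\phi\|_{L^2(b\le|y|\le2b)}\lesssim b^{1/2}[\phi]_1,\label{ca}\\
\int\rho^{-2}|\phi_{\rm rad}|\lesssim L^{1/2}[\phi]_1,\qquad\|\rho^{-1}\phi^\flat\|+\|\nn\phi^\flat\|\lesssim L[\phi]_1.\label{cb}
\end{gather}
If moreover $\phi\in H^2(B_1)$, then
\begin{gather}
\|\ve^{1/2}\rho^{-3/2}\cD\phi\|+\int\ve\rho^{-3}|\phi_{\rm ev}|\lesssim[\phi]_2,\label{cc}\\
\int\rho^{-2}|\phi_{\rm ev}|\lesssim L[\phi]_2,\qquad\|\rho^{-2}\phi^\flat_{\rm odd}\|\lesssim L^2[\phi]_2 .\label{cd}
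\end{gather}
\end{lemma}

\begin{proof}
Let $v=\rho^2\phi$ and $c_j=c_j(v)$. We use that $\int\chi\rho^{-4}\approx\ve^{-2}$, that $\int\chi|y|^2\rho^{-4}\approx L$, and that $\rho^{1/L}\approx1$ on $B_1$.

Lemma \ref{hardy} with $q=\frac32$ gives $v=c_0+c_1y+v'$ with $\|\rho^{-5/2}v'\|\lesssim\|\cD\phi\|$. Inserting this in $I_0$ and $I_1$, we get $|c_0|\lesssim\ve^{3/2}[\phi]_1$ and $|c_1|\lesssim L^{-1}[\phi]_1$. This gives the two bounds for $\phi$ in \eqref{ca}. The gradient bound follows from $\|\nn(\rho\phi)\|=2\|\db(\rho\phi)\|$.

The lemma applies to $v_{\rm rad}$ with $q=2$, and gives $\int_{B_1}\rho^{-4}|v_{\rm rad}-c_0|\lesssim L^{1/2}\|\cD\phi\|$. Using $I_0$, we find $|c_0|\lesssim\ve^2L^{1/2}[\phi]_1$, and hence the first part of \eqref{cb}. The choice $q=2-1/L$ gives $\|\rho^{-3}(v-c_0-c_1y)\|\lesssim L\|\cD\phi\|$. Together with $\|\nn\phi^\flat\|=2\|\db\phi^\flat\|$, this gives the second part.

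Next let $F=\chi\rho^{-2}\overline{\cD\phi}$, so that $\|\rho^2\db F\|\lesssim[\phi]_2$. We apply the lemma to $F$. The choice $q=-\frac32$ bounds the first term of \eqref{cc}. The choice $q=-2-\gamma$, with $\gamma\le\frac12$, gives $\|\rho^{-3+\gamma}\db v\|\lesssim\gamma^{-1}[\phi]_2$. The lemma for $v$, with $q=3-\gamma$, then yields
\[
v=c_0+c_1y+c_2y^2+v'',\qquad\|\rho^{-4+\gamma}v''\|\lesssim\gamma^{-2}[\phi]_2 .
\]
For $\gamma=1/L$, the odd part gives the last bound in \eqref{cd}. For $\gamma=\frac12$ we get $\int_{B_1}\rho^{-4}|v''|\lesssim[\phi]_2$, and then $|c_0|\lesssim\ve^2[\phi]_2$ from $I_0$. Also $|c_2|\lesssim[\phi]_2$, because $v=0$ outside $B_1$. Thus $|\phi_{\rm ev}|\lesssim[\phi]_2+\rho^{-2}|v''_{\rm ev}|$, and the two remaining bounds follow.
\end{proof}

\section{The ansatz and the equation for the remainder}

\subsection*{The approximate solution}

\begin{prop}\label{approx}
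Assume \eqref{H1}. For every $N$ there is a smooth map $U$ into $S^2$, defined for small $\tau>0$ and equal to $\ee$ outside $\{r\le\tau\log^2\tau\}$, with the following properties.
\begin{enumerate}
\item[(i)] $h^2S(U)=\tO(\ve)$ and $h^2S(U)=O(\ve\tau^{2N}e^{\jy})$.
\item[(ii)] For $|y|\le4$ we have $U=U_0+V_1+V_2$, where $V_1$ is symmetric and
\[
V_1=O\Big(\kappa\ve\rho\log\frac{2\rho}\ve\Big),\qquad V_2=O\Big(h^3\ve\rho^2\log\frac{2\rho}\ve\Big)+\tO(\ve\rho^{5/2}).
\]
\item[(iii)] $U-\ee=\tO(\ve)$ wherever $|y|$ is bounded below by a positive constant.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: the core.} By \eqref{box}, $\Box z-\df$ is smooth and vanishes at $z=0$, and $\nn z\cdot\nn z=-z^2g^{ij}\varpi_i\varpi_j$. Since $\df=O(\la^3)$, Taylor expansion gives
\[
\cE(z)=F_1+F_2+\tO(\rho^3).
\]
Here $F_k$ is homogeneous of degree $k$ in $(z,\la)$. For $\la=1$ and $\varsigma=r^2$, $F_1$ and $F_2$ are linear combinations of
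\[
\bar z,\ z,\ \frac{z\varsigma}{1+\varsigma}\qquad\text{and of}\qquad\bar z^2,\ z^2,\ \frac{z^2\varsigma}{1+\varsigma},\ \varsigma,\ \frac{\varsigma^2}{1+\varsigma}
\]
respectively. The coefficients are smooth in $(s,t)$ up to $t=0$, apart from the term $-\mu z$ in $F_1$.

We solve $A_\la P_{k+2}=F_k$ term by term. For $j=1,2$,
\[
A_1\Big(\frac{\bar z^j}j+\frac{z\bar z^{j+1}}{j+1}\Big)=4\bar z^j .
\]
For $j\ge0$, we have $A_1(z^jG(\varsigma))=z^jF(\varsigma)$ if
\[
G'(\varsigma)=-\frac{(1+\varsigma)^2}{4\varsigma^{j+1}}\int_0^\varsigma\frac{x^jF(x)}{(1+x)^2}\,dx,\qquad G(0)=0 .
\]
These formulas give functions $P_3$ (odd) and $P_4$ (even) that are smooth in $z$ and homogeneous of degrees $3$ and $4$ in $(z,\la)$. Expanding the integrals for large $\varsigma$, we find
\begin{gather}
P_3=O\big(\mu(h\rho)^3\log(2\rho/\ve)\big),\qquad P_4=O\big((h\rho)^4\log(2\rho/\ve)\big),\label{Pk}\\
P_k=P_k^\infty+\tO(\la^2r^{k-2})\quad\text{for }\la\le r\le4h.\label{Pinf}
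\end{gather}
Here $P_k^\infty=Q_k+\tilde Q_k\log(r/\la)$, with homogeneous polynomials $Q_k,\tilde Q_k$ of degree $k$ in $(z,\bar z)$. The constants in \eqref{Pk} depend only on the family $\Gamma_t$. The leading terms of the equations at infinity give
\begin{equation}\label{lead}
-z^2\Delta_z\big(z^{-2}P^\infty_{k+2}\big)=F_k|_{\la=0}.
\end{equation}

Set $P=z+P_3+P_4$. In $\cE(P)$, the terms $-A_\la P_{k+2}$ cancel $F_k$. Every other term containing $P_3$ or $P_4$ is at least quadratic in them, or comes from a part of \eqref{box} and \eqref{EP} that does not lower the degree in $(z,\la)$, or contains $\df$. Hence $\cE(P)=\tO(\rho^3)$, and
\begin{equation}\label{coreerr}
S(W(P/\la))=\tO(\la\rho)=\tO(\la^{3/2})\quad\text{for }r\le\sqrt\la .
\end{equation}

\emph{Step 2: the tail.} Let $\Box'=\Box-\df\cdot\nn_z$ and $\Psi^0=z^{-1}-z^{-2}(P_3^\infty+P_4^\infty)$. The computation of $\cE(z)$ shows that $(\Box'+\mu)z^{-1}=-z^{-2}(F_1+F_2)|_{\la=0}$ up to terms of order $r$. So, by \eqref{lead}, $(\Box'+\mu)\Psi^0$ is of order $\tau^{-C}r^{1/2}$.

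We now gain powers of $\tau$. Put $\hat z=z/\tau$ and $R=\log^2\tau$. Then
\[
\tau^2(\Box'+\mu)=\Delta_{\hat z}+K+\tau\cC,
\]
where $\cC$ has order two in the fields $\tau\pp_t$, $\pp_s$, $\hat z_i\pp_{\hat z_j}$, with coefficients smooth in $(s,z,t)$. Say that a function on $\{|\hat z|\le2R\}$ has \emph{class $q$} if it and each of its derivatives along these fields are bounded by $|\hat z|^q$ times some power of $R$. The operator $\cC$ preserves each class.

Let $F$ have class $\frac12$, so that $F$ is $C^{1/2}$ in $\hat z$ and vanishes at $\hat z=0$. Convolve $\chi(\hat z/2R)F$ with a radial fundamental solution of $\Delta_{\hat z}+K$. Subtract the combination of the Bessel solutions $J_{|j|}(\sqrt K|\hat z|)e^{ij\theta}$, $|j|\le2$, that has the same value, gradient and trace-free Hessian at $0$. Call the result $\mathcal GF$. It solves $(\Delta_{\hat z}+K)\mathcal GF=F$ for $|\hat z|\le R$, so its whole $2$-jet vanishes at $0$. By Schauder estimates, applied near $0$ and on dyadic annuli, $\mathcal GF$ has class $\frac52$.

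Let $F_0=\tau^2(\Box'+\mu)\Psi^0$, so that $\tau^CF_0$ has class $\frac12$, and define
\[
\Psi=\Psi^0-\sum_{k<k_0}\mathcal G(-\tau\cC\mathcal G)^kF_0 .
\]
Then $\tau^2(\Box'+\mu)\Psi=(-\tau\cC\mathcal G)^{k_0}F_0$ for $r\le\tau R$. If $k_0$ is large in terms of $N$, we obtain for $\la\le r\le\tau R$
\begin{equation}\label{tail}
(\Box'+\mu)\Psi=O(\tau^{2N}),\qquad\Psi-\Psi^0=\tO(r^{5/2}).
\end{equation}
The exponent hidden in $\tO$ does not depend on $k_0$, since every power of $R$ is $O(\tau^{-1})$.

\emph{Step 3: matching.} Define $U=W(P/\la)$ for $r\le\sqrt\la/2$. Elsewhere define $U=W(1/\psi_0)$, where
\[
\psi_0=\chi\Big(\frac r{\sqrt\la}\Big)\frac\la P+\Big(1-\chi\Big(\frac r{\sqrt\la}\Big)\Big)\chi\Big(\frac r{\tau R}\Big)\la\Psi .
\]
We estimate \eqref{stereo} for $\psi_0$ in $r\ge\sqrt\la/2$, using $\Box(\la\Psi)=\la(\Box+\mu)\Psi$.

For $r\approx\sqrt\la$, \eqref{Pinf} and \eqref{tail} give $1/P-\Psi=\tO(r^{5/2})$. So the first cut-off produces an error $\tO(\la^{5/4})$. The term $\df\cdot\nn_z\psi_0$ is $\tO(\la^3)$. Moreover
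\[
\psi_0,\ D_i\psi_0=\tO(\la/r),\qquad\pp_z\psi_0=\tO(\la/r^2),\qquad\pp_{\bar z}\psi_0=\tO(\la).
\]
Since $\nn_z\psi_0\cdot\nn_z\psi_0=4\pp_z\psi_0\,\pp_{\bar z}\psi_0$, the nonlinear term is $\tO(\la^3/r^3)=\tO(\la^{3/2})$. Together with \eqref{coreerr}, this shows that $S(U)=O(\la\tau^{2N})$ for $r\le\tau R/2$. For $r\ge\tau R/2$ we have $S(U)=\tO(\la)$, while $e^{\jy}\ge e^{R/(2\beta)}$ exceeds every power of $1/\tau$. This proves (i), and (iii) is clear.

Finally, Taylor's formula in either chart gives, for $|y|\le4$,
\[
U=U_0+dW_{z/\la}(P_3/\la)+dW_{z/\la}(P_4/\la)+\tO(\ve\rho^{5/2}).
\]
We take $V_1=dW_{z/\la}(P_3/\la)$. Then (ii) follows from \eqref{Pk} and $\mu h^2=\kappa$.
\end{proof}

From now on $U$ is this map, $\Pi$ is the projection onto $U^\perp$, and $V=V_1+V_2$. For $|y|\le4$, a complex function $\phi$ also denotes the field $\Pi(\Re\phi\,E_1+\Im\phi\,E_2)\perp U$. Moments and parities of fields $\perp U$ refer to this coordinate.

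\subsection*{The remainder}
A correction of size $\sigma$ may contain a multiple of $Z_1$, which has size $\sigma/\ve$ in the core. We treat that part by a change of variables. For a small complex function $\delta(s,t)$, let $\Phi_\delta$ be the diffeomorphism $y\mapsto e^{\delta\chi(y/4)}y$ at fixed $(s,t)$. Its generator is $X_\delta=\chi(y/4)(\delta y)\cdot\nn_y$. Given a field $\vp\perp U$, our ansatz is
\begin{equation}\label{ansatz}
u=\frac{U+\omega}{|U+\omega|}\circ\Phi_\delta,\qquad\omega=\vp-X_\delta U .
\end{equation}
Define $\Box_\delta$ by $(\Box_\delta F)\circ\Phi_\delta=\Box(F\circ\Phi_\delta)$, and define $\nn_\delta$, $S_\delta$, $\cL_{U,\delta}$ in the same way. Then $S_\delta(U)=\Pi\Box_\delta U$ and $\cL_{U,\delta}\omega=-\Pi\Box_\delta\omega+(U\cdot\Box_\delta U)\omega$.

Put $\ell=\log(1+|\omega|^2)$. The map $u$ solves the flow if and only if $\Box_\delta(U+\omega)-\nn_\delta\ell\cdot\nn_\delta(U+\omega)$ is a multiple of $U+\omega$. The multiple is found by taking the inner product with $U$. Projecting onto $U^\perp$, we obtain the equivalent equation $S_\delta(U)-\cL_{U,\delta}\omega+\mathcal Q=0$, where
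\begin{equation}\label{Q}
\mathcal Q=-\nn_\delta\ell\cdot(\nn_\delta U+\Pi\nn_\delta\omega)+\big[S_\delta(U)\cdot\omega+2\nn_\delta U\cdot\nn_\delta\omega-\nn_\delta\ell\cdot(\omega\cdot\nn_\delta U)\big]\omega .
\end{equation}
The part of $S_\delta(U)$ that is linear in $\delta$ is $S'\delta=-\cL_U(X_\delta U)-\Pi X_\delta S(U)$. So $u$ is a solution if and only if
\begin{equation}\label{eq}
h^2\cL_U\vp=h^2S(U)+\cN,\qquad\cN=\cN_1+\cN_2+\cN_3+\cN_4,
\end{equation}
where
\begin{align*}
\cN_1&=h^2\big(S_\delta(U)-S(U)-S'\delta\big),&\cN_2&=-h^2\Pi X_\delta S(U),\\
\cN_3&=-h^2(\cL_{U,\delta}-\cL_U)\omega,&\cN_4&=h^2\mathcal Q .
\end{align*}
The function $\delta$ is still at our disposal.

\section{Solving the inner and outer problems}

We measure right hand sides $f\perp U$ by
\[
\|f\|_Y=\big\|\rho\,e^{-\jy}\sigma^{-1}f\big\|_m+\sum_{j=0,1}\big|\sigma^{-1}I_j(f)\big|_m .
\]
Let $\hat t_0$ be the value of $\hat t$ at $\tau=\tau_0$. Fix $\zeta=\zeta_1(x)\zeta_2(\hat t-\hat t_0)$, where $\zeta_1\in C_c^\infty(\Omega_1)$ equals $1$ near $\bar\Omega$, and $\zeta_2$ is smooth, $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$. Then $\|\zeta f\|_Y\lesssim\|f\|_Y$. Let $Y$ be the space of fields of finite norm supported in $\operatorname{supp}\zeta$. Its norm is equivalent to a Hilbert norm.

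\subsection{Linear theory for the inner problem}
Let $\Delta_\Sigma$ be the Laplacian of $\Gamma_0$. The model for $h^2\cL_U$ in $|y|\le1$ is
\[
\cL_0=\pp_0-h^2\Delta_\Sigma+\cA,\qquad\pp_0\phi=\rho^{-2}\pp_{\hat t}(\rho^2\phi)=\dot\phi+O(\kappa\ve^2\rho^{-2})\phi .
\]
The derivative $\pp_0$ is chosen so that
\begin{equation}\label{comm}
\pp_0Z_j=0,\qquad[\pp_0,\cD]=0,\qquad[\pp_0,\cA]=O(\ve^2\rho^{-3})\,\cD .
\end{equation}
Let $\chi_b$ be a fixed nonnegative radial bump function, rescaled so that it is supported in $b\le|y|\le2b$. Put $G_j=\chi_bZ_j/I_j(\chi_bZ_j)$ for $j=0,1$. Then $I_i(G_j)$ is $1$ if $i=j$ and $0$ otherwise, and $\|G_j\|\lesssim b^{1-j}\le1$ uniformly in $b$.

\begin{prop}\label{inner}
There are $b,\kappa_0>0$ such that the following holds for $\kappa\le\kappa_0$ and small $\tau_0$. For $f\in Y$ there are $\phi$ and $g_0(s,t),g_1(s,t)$, linear in $f$, such that
\begin{equation}\label{innereq}
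\cL_0\phi=f+g_0G_0+g_1G_1\ \text{ in }|y|<1,\qquad\phi|_{|y|=1}=0,\qquad I_0(\phi)=I_1(\phi)=0 .
\end{equation}
If $\mathcal P$ is $\pp_0$, $\cA$, or $(h\pp_s)^i(\rho\pp_y)^k$ with $i+k\le2$, then
\begin{equation}\label{in1}
\|\rho\sigma^{-1}\mathcal P\phi\|_m+|\sigma^{-1}g_j|_m\lesssim\|f\|_Y .
\end{equation}
If $\pp^\alpha=\pp_0^k(h\pp_s)^l$ with $k+l\le m$, then
\begin{equation}\label{in2}
\big|\sigma^{-1}[\pp^\alpha\phi]_2\big|_0+\big|\sigma^{-1}[h\pp_s\pp^\alpha\phi]_1\big|_0\lesssim\|f\|_Y .
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1: the choice of $g_j$.} We have $\pp_{\hat t}I_j(\phi)=I_j(\pp_0\phi)+I_j'(\phi)$, where $I_j'(\phi)=-4I_j(\ve\dot\ve\rho^{-2}\phi)$. By \eqref{ca} and \eqref{cc},
\begin{equation}\label{Iprime}
|I_j'(\phi)|\lesssim\kappa[\phi]_2 .
\end{equation}
The functionals produced by further time derivatives obey the same bound. The function $\cA(\chi Z_j)$ is bounded and supported in $|y|\ge\frac12$, so
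\begin{equation}\label{IA}
|I_j(\cA\phi)|\lesssim\|\phi\|_{L^2(1/2\le|y|\le1)} .
\end{equation}
We set
\[
g_j=I_j(\cA\phi)-I_j'(\phi)-I_j(f)
\]
and solve the resulting Dirichlet problem with $\phi=0$ at $\hat t_0$. On bounded time intervals it is a bounded perturbation of a standard parabolic problem on $\Sigma\times B_1$. So it has a unique solution, which vanishes for $\hat t\le\hat t_0+1$. Applying $I_j$ to the equation gives $(\pp_{\hat t}-h^2\Delta_\Sigma)I_j(\phi)=0$. Hence $I_j(\phi)=0$.

\emph{Step 2: the basic estimate.} Let $w(\hat t)>0$ satisfy $|\dot w|\le3\kappa w$. Suppose that $\phi$ vanishes initially and on $|y|=1$, and that $\cL_0\phi=F+\sum_jI_j(\cA\phi)G_j$. We claim that
\begin{equation}\label{basic}
\begin{aligned}
\iint w\big(\|\pp_0\phi\|^2+\|h^2\Delta_\Sigma\phi\|^2&+\|h\nn_s\cD\phi\|^2+[\phi]_2^2\big)\\
&\lesssim\iint w\big(\|F\|^2+|I_0(\phi)|^2+|I_1(\phi)|^2\big).
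\end{aligned}
\end{equation}
The integrals are in $ds\,d\hat t$, up to any finite time.

Multiply the equation by $w\bar\phi$ and integrate. By \eqref{IA} and \eqref{ca}, the terms with $G_j$ contribute at most $Cb^{1/2}[\phi]_1^2$, with $C$ independent of $b$. Therefore
\[
\iint w\big(\|h\nn_s\phi\|^2+4\|\cD\phi\|^2\big)\le\iint w\big(\|F\|\,\|\phi\|+C(b^{1/2}+\kappa)[\phi]_1^2\big).
\]
We now fix $b$ small, and later constants may depend on it. For small $\kappa$, the integral of $w(\|h\nn_s\phi\|^2+[\phi]_1^2)$ is then bounded by the right side of \eqref{basic}.

Next we square the equation. For $\mathcal J=-h^2\Delta_\Sigma+\cA$, \eqref{comm} gives
\begin{gather*}
\Big|2\Re\int_\Sigma\langle\pp_0\phi,\mathcal J\phi\rangle-\frac d{d\hat t}\int_\Sigma\langle\phi,\mathcal J\phi\rangle\Big|\lesssim\int_\Sigma\langle\phi,\mathcal J\phi\rangle,\\
\int_\Sigma\|\mathcal J\phi\|^2=\int_\Sigma\big(\|h^2\Delta_\Sigma\phi\|^2+\|\cA\phi\|^2+8\|h\nn_s\cD\phi\|^2\big).
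\end{gather*}
Integrating against $w$ proves \eqref{basic}.

\emph{Step 3: derivatives.} By approximation on bounded time intervals we may assume that $f$ is smooth. We apply \eqref{basic} to $\pp_0^k(-\Delta_\Sigma)^{l/2}\phi$, for $k+l\le m$, with $w=\sigma^{-2}h^{2l+2-n}$. This weight is allowed by \eqref{scales}. Powers of $\Delta_\Sigma$ commute with the whole problem, and we argue by induction on $k$.

The terms from $f$ and $I_j(f)$ are bounded by $\|f\|_Y$. The term in which $I_j'$ acts on the top derivative is absorbed by \eqref{Iprime}, if $\kappa_0$ is small. All other terms of $F$, and the moments of $\pp_0^k\phi$, involve only $\pp_0^{k'}\phi$ with $k'<k$. By \eqref{comm}, \eqref{cc} and \eqref{Iprime}, they are bounded by $[\pp_0^{k'}\phi]_2+\|h^2\Delta_\Sigma\pp_0^{k'}\phi\|$. The induction closes. It proves \eqref{in2} and the bound for $g_j$.

By \eqref{ca}, we also control the derivatives of $\phi$ in \eqref{in1} that contain at most one factor $\rho\pp_y$. The operator $\rho^2\cA$ is uniformly elliptic with respect to $\rho\pp_y$. We use its interior and boundary estimates on $B_\ve$ and on dyadic annuli. They bound a derivative of $\phi$ with $k\ge2$ factors $\rho\pp_y$ by terms of lower order and by derivatives of
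\[
\cA\phi=f+g_0G_0+g_1G_1-\pp_0\phi+h^2\Delta_\Sigma\phi
\]
with at most $k-2$ such factors. Induction on $k$ completes the proof of \eqref{in1}.
\end{proof}

\begin{lemma}\label{pert}
Write $h^2\cL_U=\cL_0+\cB$ in $|y|\le1$. The function $\phi$ of Proposition \ref{inner} satisfies $\|\chi\cB\phi\|_Y\lesssim(\kappa+o(1))\|f\|_Y$.
\end{lemma}

\begin{proof}
We claim that $\cB=\cB_1+\cB_2+\cB_3+\cB_4$, where:
\begin{itemize}
\item $\cB_1$ has order two in $h\pp_s$, with coefficients $O(\tau)$ independent of $y$;
\item $\cB_2$ is complex linear, preserves modes, has order at most one in each of $h\pp_s$ and $\rho\pp_y$, and has coefficients $O(h)$;
\item $\cB_3$ has order two in $\rho\pp_y$, preserves parity, and has coefficients $O(h^2)+O(\kappa\ve/\rho)$;
\item $\cB_4$ has order two in $(h\pp_s,\rho\pp_y)$, with coefficients $O(h\rho)$.
\end{itemize}

Consider first $h^2\cL_{U_0}$. In \eqref{box}, freeze $g^{ij},p^i$ at $z=0$ and replace $\mathbf b$ by its linear part. The errors, and the term with $\df$, go into $\cB_4$. The terms containing only $s$-derivatives give $-h^2\Delta_\Sigma+\cB_1$. At fixed $z$ we have $h^2\pp_t=\pp_{\hat t}+\beta h\,y\cdot\nn_y$. The frame $E_1,E_2$ is parallel along rays, hence also in time, and the projected derivative $\pp_\theta$ acts on $\phi$ as $\pp_\theta-2i|y|^2\rho^{-2}$. So the terms $\beta h\,y\cdot\nn_y$ and $2hg^{ij}\varpi_i\pp_\theta\,h\pp_{s_j}$ form $\cB_2$. The remaining geometric terms have coefficients $O(h^2)$ and preserve parity. They go into $\cB_3$, and so does $\pp_{\hat t}-\pp_0$.

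To pass from $U_0$ to $U$ we use \eqref{compare} and Proposition \ref{approx}. Note that $\nn_yU_0=O(\ve\rho^{-2})$, while $D_iU_0$ and $h^2S(U_0)$ are $\tO(\ve/\rho)$. The terms that contain $\nn_yU_0$ and are linear in $V_1$ preserve parity. Their coefficients are $O(\kappa\ve^2\rho^{-2}\log(2\rho/\ve))$, so they go into $\cB_3$. The corresponding terms with $V_2$ have coefficients $O(h^3\ve)+\tO(\ve^2\rho^{-1/2})$. All others have coefficients $\tO(\ve^2)$. Both kinds go into $\cB_4$, and the claim is proved.

By \eqref{in1}, $\|\rho\sigma^{-1}\cB\phi\|_m\lesssim(\kappa+o(1))\|f\|_Y$. This also bounds the moments of $(1-\chi)\cB\phi$. It remains to estimate those of $\cB\phi$.

First, $I_j(\cB_1\phi)=\cB_1I_j(\phi)=0$. Next, $\|\rho^{-1}\|_{L^2(B_1)}\lesssim L^{1/2}$ and $\|\ve\rho^{-2}\|\lesssim1$, and $hL^{1/2}=o(1)$. So the Cauchy--Schwarz inequality gives
\[
|I_1((\cB_2+\cB_3+\cB_4)\phi)|+|I_0(\cB_4\phi)|\lesssim(\kappa+o(1))\sum_{\mathcal P}\|\mathcal P\phi\| .
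\]
In the two remaining moments we move all $y$-derivatives onto $\chi Z_0$. By \eqref{cb}--\eqref{cd},
\begin{align*}
|I_0(\cB_2\phi)|&\le C_\beta h\int\rho^{-2}\big(|\phi_{\rm rad}|+|h\nn_s\phi_{\rm rad}|\big)\le o(1)\big([\phi]_1+[h\nn_s\phi]_1\big),\\
|I_0(\cB_3\phi)|&\lesssim\int\big(C_\beta h^2+\kappa\ve\rho^{-1}\big)\rho^{-2}|\phi_{\rm ev}|\lesssim(\kappa+o(1))[\phi]_2 .
\end{align*}
Unit derivatives in $(s,t)$ preserve the size and the symmetry of all these kernels. Hence \eqref{in1} and \eqref{in2} give the result.
\end{proof}

\subsection{Linear theory for the outer problem}
Let
\[
Q'=\{(x,t):\ x\in\Omega_2,\ 0<\tau<2\tau_0,\ |y|>b/8\}.
\]
We solve the heat equation in $Q'$ with no initial or boundary condition. We write $\langle b\rangle=(1+b^2)^{1/2}$.

\begin{prop}\label{outer}
There are $a_0,M_0\ge2$, depending only on $b$ and $\eta$, such that the following holds for $a=a_0+\beta$, $M\ge M_0$ and small $\tau_0$. There is a linear map $F\mapsto\psi$, defined on functions supported in $|y|\ge b$, such that $h^2(\pp_t-\Delta)\psi=F$ in $Q'$ and
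\[
\|e^{-\Theta}\sigma^{-1}\psi\|_{0,Q'}\lesssim e^{-M\langle b\rangle}\|e^{-\jy}\sigma^{-1}F\|_{0,Q'} .
\]
\end{prop}

\begin{proof}
Put
\[
d=h\jy=(h^2+\eta^2)^{1/2},\quad\Lambda=\frac{Me^{ad}}h,\quad k=a+\frac{h^2}{d^3},\quad\tilde\Theta=\Theta+\log(\sigma h^{1+n/2}).
\]
We may assume that $ah\le1$. In $Q'$, the quantities $\eta/d$ and $|\nn\eta|$ are bounded above and below. We have $\nn\Theta=\Lambda\nn d$ and
\[
\nn^2\Theta=\Lambda\Big(a\,\nn d\otimes\nn d+\frac{h^2}{d^3}\nn\eta\otimes\nn\eta+\frac\eta d\,\nn^2\eta\Big).
\]
The only unbounded eigenvalue of $\nn^2r$ is $1/r>0$, so $\nn^2\eta\ge-C$. Therefore
\begin{equation}\label{convex}
\nn^2\Theta\ge-C\Lambda,\qquad\nn^2\Theta(\nn\Theta,\nn\Theta)\ge c\Lambda^3k-C\Lambda^3 .
\end{equation}

Since $1+\beta\le a$, we have $|\nn^jd|\lesssim d^{1-j}$, $|d_t|\lesssim a$, $|\nn d_t|\lesssim a/d$ and $|d_{tt}|\lesssim a^2/d$. We also have $\Theta\le\Lambda/a$ and $\Theta_t=\beta\Theta/h+\Lambda d_t$. The first two time derivatives of $\tilde\Theta-\Theta$ are $\lesssim h^{-2}$ and $\lesssim\beta h^{-3}$. It follows that
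\begin{equation}\label{lower}
\begin{gathered}
|\Delta^2\Theta|\lesssim\Lambda(a+d^{-1})^3\lesssim\frac{\Lambda k}{h^2},\qquad|\Delta\Lambda|\lesssim\frac\Lambda{h^2},\\
|\tilde\Theta_t|\lesssim\frac\Lambda h,\qquad|\nn\Theta_t|\lesssim\frac{\Lambda a}h,\qquad|\tilde\Theta_{tt}|\lesssim\frac{\Lambda a}{h^2}.
\end{gathered}
\end{equation}

For real $w\in C_c^\infty(Q')$, write $e^{\tilde\Theta}(\pp_t+\Delta)(e^{-\tilde\Theta}w)=T_1w+T_2w$, where
\[
T_1=\Delta+|\nn\Theta|^2-\tilde\Theta_t,\qquad T_2=\pp_t-2\nn\Theta\cdot\nn-\Delta\Theta .
\]
Integration by parts in $dx\,dt$ gives
\[
2\int T_1w\,T_2w=\int4\nn^2\Theta(\nn w,\nn w)+\big(4\nn^2\Theta(\nn\Theta,\nn\Theta)-\Delta^2\Theta-4\nn\Theta\cdot\nn\Theta_t+\tilde\Theta_{tt}\big)w^2 .
\]
By \eqref{convex}, \eqref{lower} and $1/h\le\Lambda/M$, the right side is at least
\[
(c-C/M)\int\Lambda^3kw^2-C\int\big(\Lambda|\nn w|^2+\Lambda^3w^2\big).
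\]
Pairing $T_1w$ with $\Lambda w$, we also get
\[
\int\Lambda|\nn w|^2\le\int\Lambda^{-1}|T_1w|^2+C\int\Lambda^3w^2 .
\]
Now $\Lambda^{-1}\le h=o(1)$ and $k\ge a_0$. So, if $a_0$ and $M_0$ are large, we obtain the Carleman estimate
\[
\int\Lambda^3k\,e^{2\tilde\Theta}v^2\lesssim\int e^{2\tilde\Theta}|(\pp_t+\Delta)v|^2,\qquad v\in C_c^\infty(Q').
\]

Since $\Lambda^3k\ge h^{-4}\jy^{-3}$, the functional $-(\pp_t+\Delta)v\mapsto\int h^{-2}Fv$ is bounded on a subspace of $L^2(e^{2\tilde\Theta}dx\,dt)$. The Riesz theorem on the closure of this subspace gives a distributional solution $\psi$, linear in $F$, with
\[
\int e^{-2\tilde\Theta}|\psi|^2\lesssim\int\jy^3e^{-2\tilde\Theta}|F|^2 .
\]
Finally, $\Theta\ge M\jy$ and $M\ge2$ imply $\jy^{3/2}e^{-\Theta}\lesssim e^{-M\langle b\rangle}e^{-\jy}$ for $|y|\ge b$.
\end{proof}

\subsection{Gluing the two solutions}
Given $f\in Y$, let $\phi,g_0,g_1$ be as in Proposition \ref{inner}. The field
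\[
f^{out}=(1-\chi)f-g_0G_0-g_1G_1-[h^2\cL_U,\chi]\phi
\]
is supported in $\{|y|\ge b\}\cap\operatorname{supp}\zeta$. There $U$ is close to $\ee$, so $f^{out}=\Pi F$ for a unique $F\perp\ee$. By \eqref{in1}, $\|e^{-\jy}\sigma^{-1}F\|_m\lesssim\|f\|_Y$. Let $\psi\perp\ee$ be given by Proposition \ref{outer}, and let $\chi_1=1-\chi(2y/b)$. We define
\begin{equation}\label{defphi}
\vp=\chi\phi+\Pi(\chi_1\psi),\qquad\delta=\frac{\mathfrak c(\phi)}{2\ve}.
\end{equation}
Both are linear in $f$. The oscillation of $\Theta$ on parabolic cylinders of radius comparable to $h$ is bounded independently of $\tau$. So interior estimates for the heat equation give
\begin{equation}\label{psi}
\|e^{-\Theta}\sigma^{-1}(h\pp_x)^j(\chi_1\psi)\|_m\le C_{M,a}\|f\|_Y,\qquad j\le2 .
\end{equation}

\begin{lemma}\label{glue}
We have $h^2\cL_U\vp=f+\cR f$ in $\Omega_1\times(-\tau_0,0)$, where
\[
\|\cR f\|_Y\lesssim\big(\kappa+e^{-M(\langle b\rangle-\langle b/2\rangle)}+o(1)\big)\|f\|_Y .
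\]
\end{lemma}

\begin{proof}
By construction,
\[
\cR f=\chi\cB\phi+\Pi[h^2(\pp_t-\Delta),\chi_1]\psi+h^2(\cL_U\Pi-\Pi\cL_{\ee})(\chi_1\psi).
\]
The first term is covered by Lemma \ref{pert}. The other two vanish for $|y|\le b/4$, so their moments need no separate estimate.

The second term is supported in $b/4\le|y|\le3b/8$. In the larger region $b/8<|y|<b/2$, the function $\psi$ solves the homogeneous heat equation and $\Theta\le M\langle b/2\rangle+1$. Interior estimates and Proposition \ref{outer} give the stated bound, with a constant independent of $M$.

By \eqref{compare} with $U'=\ee$, the third term is a first order operator with coefficients $\tO(\ve^2)$ applied to $\chi_1\psi$. By \eqref{psi} and \eqref{Theta}, its norm is $o(1)\|f\|_Y$.
\end{proof}

\subsection{The nonlinear terms}
Let $\cN(f)$ be the term $\cN$ in \eqref{eq} for the choice \eqref{defphi}.

\begin{lemma}\label{nonlin}
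If $N$ is large, then $\|\cN(f)\|_Y=o(1)$ uniformly for $\|f\|_Y\le1$.
\end{lemma}

\begin{proof}
\emph{Step 1: bounds for $\delta$ and $\omega$.} From \eqref{in1} and $|\mathfrak c(\phi)|\lesssim\|\phi\|$ we get
\begin{equation}\label{delta}
\delta,\ \dot\delta,\ h\pp_s\delta,\ (h\pp_s)^2\delta\prec\tau^N .
\end{equation}
In particular $\Phi_\delta$ is a diffeomorphism. We claim that for $|y|\le3$
\begin{equation}\label{omega}
\begin{gathered}
(h\pp_s)^i(\rho\pp_y)^k\omega\prec\sigma\quad(i\le1,\ i+k\le2),\\
(h\pp_s)^2\omega,\ \cA\omega\prec\sigma/\rho,\qquad\omega_{\rm odd},\ \rho\pp_y(\omega_{\rm odd})\prec\sigma\rho .
\end{gathered}
\end{equation}
For $|y|\ge b/4$ this follows from \eqref{in1}, \eqref{psi} and \eqref{delta}. For $|y|\le b/4$, the coordinate of $X_\delta U_0$ is $2\ve\delta Z_1=\mathfrak c(\phi)Z_1$. Hence $\omega=\phi^\flat-\Pi X_\delta V$. The last term is $\prec\sigma\rho$, and so are its spatial unit derivatives up to order two. So it suffices to prove \eqref{omega} for $\phi^\flat$.

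The bounds by $\sigma/\rho$ follow from \eqref{in1}, since $\cA\phi^\flat=\cA\phi$. By \eqref{in2}, \eqref{cb} and \eqref{cd}, the functions
\[
(\pp^\alpha\phi)^\flat,\quad(h\pp_s\pp^\alpha\phi)^\flat,\quad\rho\pp_y(h\pp_s\pp^\alpha\phi)^\flat,\quad\rho^{-1}(\pp^\alpha\phi)^\flat_{\rm odd},
\]
divided by $L^2\sigma$, are bounded in $\|\cdot\|_0$ for $|\alpha|\le m$.

Commuting $\flat$ with powers of $\pp_0$ produces terms $\mathfrak c'(\phi')Z_1$. Here $\phi'$ is a derivative of $\phi$ in $(s,t)$ of order at most $m$, and $\mathfrak c'$ is obtained by differentiating the kernel of $c_1$ in time. Since $c_1(y)=1$ at all times, $\mathfrak c'(Z_1)=0$. Therefore
\[
|\mathfrak c'(\phi')|\,\|\rho^{-2}Z_1\|\lesssim\ve^{-2}\|(\phi')^\flat_{\rm odd}\|_{L^2(B_\ve)}\lesssim L^2[\phi']_2 ,
\]
and these terms satisfy the same bounds. The remaining derivatives $\rho\pp_y$ follow from the elliptic estimates for $\rho^2\cA$. We apply them to $\phi^\flat$ and to its odd part, using $\rho^2\cA\phi^\flat\prec\sigma\rho$. This proves \eqref{omega}.

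\emph{Step 2: reduction to the core.} We shall prove that
\begin{equation}\label{goal}
\cN\prec\tau^N\sigma/\rho,\qquad I_0(\cN)\prec\tau^N\sigma .
\end{equation}
The first bound implies $I_1(\cN)\prec\tau^N\sigma$, by the Cauchy--Schwarz inequality. Then $\|\cN\|_Y\le\tau_0^{N-C}$ with $C$ independent of $N$, which proves the lemma. In the same way, a term whose even part is $\prec\tau^N\sigma$ satisfies the second bound.

The term $\cN_2$ satisfies \eqref{goal} by Proposition \ref{approx}(i) and \eqref{delta}. The operator $h^2(\Box_\delta-\Box)$ vanishes for $|y|\ge3$ and contains no time derivative. Its coefficients are smooth functions of the quantities in \eqref{delta} and vanish with them. So $\cN_1,\cN_3\prec\tau^N\sigma$ for $|y|\ge1$. In that region $\omega,h\nn\omega\prec\ve^{3/4}$, by \eqref{psi} and \eqref{Theta}. Hence
\[
\cN_4\prec\ve\cdot\ve^{3/2}+\ve^{9/4}\le\tau^N\sigma\qquad\text{for }|y|\ge1 .
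\]

\emph{Step 3: the core.} For $|y|\le1$ the change of variables is $y\mapsto e^\delta y$. It multiplies $\Delta_y$ by $e^{2\Re\delta}$, and it replaces $\pp_s$ by $\pp_s+((\pp_s\delta)y)\cdot\nn_y$, and likewise for $\pp_{\hat t}$. Freezing coefficients as in Lemma \ref{pert}, we get
\begin{equation}\label{boxd}
h^2(\Box_\delta-\Box)=(e^{2\Re\delta}-1)\Delta_y+\cC_1+\cC_2 .
\end{equation}
Here $\cC_1$ is a combination of the operators $J$, $JJ'$ and $J\,h\pp_s$, where $J,J'$ are among the fields $y_i\pp_{y_j}$. Its coefficients depend only on $(s,t)$ and are $\prec\tau^N$. The operator $\cC_2$ has order two in $(h\pp_s,\rho\pp_y)$, no term of order zero, and coefficients $\prec\tau^N\rho$. If the part linear in $\delta$ is removed from \eqref{boxd}, then $\tau^N$ improves to $\tau^{2N}$ in all three terms.

\emph{The term $\cN_1$.} We have $\Pi\Delta_yU=\Pi(\Delta_yV+|\nn_yU_0|^2V)$. By Proposition \ref{approx}(ii), each of
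\[
\Pi\Delta_yU,\quad\Pi JU,\quad\Pi JJ'U,\quad\Pi Jh\pp_sU
\]
is an odd function of size $\tO(\ve/\rho)$ plus a term $\tO(\ve)$. The contribution of $\cC_2$ is $\prec\tau^{2N}\ve$. So $\cN_1\prec\tau^{2N}\ve/\rho$, with even part $\prec\tau^{2N}\ve=\tau^N\sigma$.

\emph{The term $\cN_3$.} By \eqref{omega}, the contributions of $\cC_1$ and $\cC_2$ are $\prec\tau^N\sigma$. The remaining one is $(e^{2\Re\delta}-1)(\Pi\Delta_y\omega+|\nn_yU|^2\omega)$. By \eqref{compare}, with $\Delta_y$ in place of $\Box$, it equals $-(e^{2\Re\delta}-1)\cA\omega$ up to a term $\prec\tau^N\sigma$. Now $\cA\omega\prec\sigma/\rho$, and $I_0(\cA\omega)\prec\sigma$ by \eqref{IA}. Since $\delta$ does not depend on $y$, $\cN_3$ satisfies \eqref{goal}.

\emph{The term $\cN_4$.} The terms of \eqref{Q} of order at least three in $\omega$ contribute $\prec\sigma^3\rho^{-2}\le\tau^{2N}\sigma$. Among the quadratic terms, those containing $S_\delta(U)$, a tangential part of the gradients, or a factor $V$ contribute $\prec\sigma^2$. What is left is
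\[
2e^{2\Re\delta}\big[(\nn_yU_0\cdot\nn_y\omega)\,\omega-(\omega\cdot\nn_y\omega)\cdot\nn_yU_0\big],
\]
with $\omega$ now read as a field $\perp U_0$. This is $\prec\ve\sigma^2\rho^{-3}\le\tau^N\sigma/\rho$. Each term of its even part contains a factor $\omega_{\rm odd}$. By \eqref{omega}, the even part is therefore $\prec\ve\sigma^2\rho^{-2}\le\tau^N\sigma$. This proves \eqref{goal}.
\end{proof}

\subsection{Choice of constants and the fixed point}
\begin{proof}[Proof of Proposition \ref{main}]
The number $b$ is fixed by Proposition \ref{inner}, and $a_0$ by Proposition \ref{outer}. By Lemma \ref{glue}, we can fix $\kappa$ small and $M$ large so that $\|\zeta\cR f\|_Y\le(\frac14+o(1))\|f\|_Y$. These choices do not depend on $\beta$, $\Omega$ or $N$. Given $\beta$ and $\Omega$ satisfying \eqref{H1} and \eqref{H2}, we take $N$ large. Then Lemma \ref{nonlin} applies, and $\|h^2S(U)\|_Y=o(1)$ by Proposition \ref{approx}(i). Finally we take $\tau_0$ small. The map
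\[
\mathcal F(f)=\zeta\big(h^2S(U)+\cN(f)-\cR f\big)
\]
then sends the closed unit ball of $Y$ into itself.

This ball is convex, and it is compact and metrizable in the weak topology. Suppose that $f_k\rightharpoonup f$ in it. The corresponding $\vp_k,\delta_k$ converge weakly in $H^m_{loc}$, and hence in $C^2_{loc}$. So $\cN(f_k)\to\cN(f)$ locally uniformly, and $\mathcal F(f_k)\rightharpoonup\mathcal F(f)$. By the Schauder--Tychonoff theorem, $\mathcal F$ has a fixed point.

For this fixed point, \eqref{eq} holds wherever $\zeta=1$. Thus \eqref{ansatz} defines a $C^2$ solution of the flow near $\bar\Omega$ for small $\tau$. It is smooth by parabolic regularity.

On a compact subset of $\Omega_1\setminus\Gamma_0$ and for small $\tau$, we have $U=\ee$ and $\Phi_\delta$ is the identity. There $u-\ee$ and its gradient are bounded by $\tau^{-C}\la^{3/4}$. Interior estimates give bounds of the same form for all derivatives near $\bar\Omega$, which is (B1).

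By \eqref{delta}, $|\delta|+|h\pp_s\delta|\le\tau$. By Proposition \ref{approx}, \eqref{omega} and \eqref{psi}, the functions $U-U_0$ and $\omega$ and their first spatial unit derivatives are bounded by $\la^{1/2}$ near $\Gamma_0$. This gives (B2). It also shows that $\nn(u-U_0)\to0$ in $L^2$ near $\Gamma_0$. Since $|\nn U_0|^2dx\rightharpoonup8\pi\mathcal H^{n-2}|_{\Gamma_0}$, we obtain (B3).
\end{proof}

\section{The proofs of the theorems}

\subsection{The proof of Theorem \ref{t1}}
Mean curvature flow cannot in general be solved backwards from an analytic submanifold. The following lemma, an instance of optimal truncation of a Gevrey series, is enough for us.

\begin{lemma}\label{back}
If $\Gamma$ is real-analytic, there are $c_*>0$ and a smooth family $\Gamma_t$, defined for small $\tau\ge0$, such that $\Gamma_0=\Gamma$ and $|\pp^\alpha_{s,t}\df|\le C_\alpha e^{-c_*/\tau}$ for all $\alpha$.
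\end{lemma}

\begin{proof}
Let $\Sigma=\Gamma$, let $\xi_0$ be the inclusion, and let $H[\xi]$ be the mean curvature vector of an immersion $\xi$. Choose nested thin tubes $\Sigma_q$, $1\le q\le2$, around $\Sigma$ in a complexification, with radii proportional to $q$. Holomorphic functions on them satisfy the Cauchy estimates $\|F\|_{C^2(\Sigma_{q'})}\le C(q-q')^{-2}\sup_{\Sigma_q}|F|$. The expression $H[\xi]$ is a holomorphic function of the $2$-jet of $\xi$ near that of $\xi_0$. For complex $t$ we define
\[
\xi_{j+1}=\xi_0+\int_0^tH[\xi_j]\,dt' .
\]

Fix $k\ge1$ and put $q_j=2-\sqrt{j/k}$, so that $(q_j-q_{j+1})^{-2}\le4k(j+1)$. We claim that there are constants $C,C_1,c$, independent of $k$, such that
\[
\sup_{\Sigma_{q_j}}|\xi_{j+1}-\xi_j|\le C|t|\,(C_1k|t|)^j\qquad\text{for }0\le j\le k,\ |t|\le c/k .
\]
Suppose that this holds up to some $j<k$. Passing to the $C^2$ norm on $\Sigma_{q_{j+1}}$ costs a factor $C'k(j+1)$. The sum of these $C^2$ norms is small if $c$ is small, so the iterates stay in a set where $H$ is Lipschitz. Integration in $t$ then gains a factor $|t|/(j+2)$, which gives the bound for $j+1$.

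Taking $C_1c\le e^{-1}$, we get $|\xi_{k+1}-\xi_k|\le Ce^{-k}$ on $\Sigma_1\times\{|t|\le c/k\}$. For real $s$ and $t\le0$ we set
\[
\xi=\xi_1+\sum_{k\ge1}\chi(k\tau/c)\,(\xi_{k+1}-\xi_k).
\]
By the Cauchy estimates, each derivative of the $k$-th term is bounded by a constant times $e^{-k/2}$. So $\xi$ is smooth up to $t=0$, and it is an embedding for small $\tau$. Given $\tau$, let $k=\lfloor c/(2\tau)\rfloor$. Then $\xi-\xi_k$ and $\pp_t\xi_k-H[\xi_k]=\pp_t(\xi_k-\xi_{k+1})$ are bounded by $C_\alpha e^{-k/2}$, together with their derivatives. The lemma follows.
\end{proof}

Take this family. Let $\Omega_*$ be a fixed thin tubular neighborhood of $\Gamma$, and let $\eta=r$. Let $\kappa,a_0,M$ be given by Proposition \ref{main}. Choose $\beta$ so large that $3\kappa/\beta^2\le c_*$. Then \eqref{H1} holds. With $\beta$ fixed, \eqref{H2} holds for every tubular neighborhood $\Omega$ of sufficiently small radius $\bar\eta$. Proposition \ref{main} gives the solution, and we take its traces as $u_0$ and $u_b$. \qed

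\subsection{The proof of Theorem \ref{t2}}
Here $\df=0$, so \eqref{H1} holds for every $K$. Take balls $\Omega_*$ and $B$ with $\Omega\Subset\Omega_*\Subset B$. We construct $\eta$ by the device used in \cite{FI}.

Choose a smooth positive Morse function on $\bar B\setminus\Gamma_0$ that equals $\operatorname{dist}(\cdot,\Gamma_0)$ on a thin closed tube around $\Gamma_0$ and has no critical points on $\pp B$. It has finitely many critical points. The complement of the tube in $B$ is connected, because the codimension is two. So a diffeomorphism compactly supported in this complement moves all the critical points out of $\bar\Omega_*$. Call the resulting function $\eta_0$, and set
\[
\eta(x,t)=\eta_0(x)+\tilde\chi(x)\big(\operatorname{dist}(x,\Gamma_t)-\operatorname{dist}(x,\Gamma_0)\big).
\]
Here $\tilde\chi$ is a cut-off supported in the tube and equal to $1$ near $\Gamma_0$. This function is admissible for small $\tau$. Condition \eqref{H2} holds for all small $\beta$, that is, for all large $K=\kappa/\beta^2$. Proposition \ref{main} applies. \qed

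\subsection{The proof of Theorem \ref{t3}}
Let $u$ be the solution given by Theorem \ref{t1} or \ref{t2}. Let $\T^n=\R^n/(2\pi A\mathbb Z)^n$, with $A$ so large that $\bar\Omega$ embeds in it. For small $\tau$, define $\hat u$ on $\T^n$ by normalizing $\ee+\tilde\chi\,(u-\ee)$, where $\tilde\chi\in C_c^\infty(\Omega)$ equals $1$ near $\Gamma$. Extend $\hat u$ by $\ee$ for $t\ge0$. By (B1), $\hat u$ is smooth away from $\Gamma\times\{0\}$. The error $F=S(\hat u)$ is smooth and vanishes for $t\ge0$. It is supported over a fixed compact set $\mathcal K\subset\T^n\setminus\Gamma$. Hence
\[
F_T=\chi(|t|/2T)\,F\to0\quad\text{in }C^\infty\text{ as }T\to0,
\]
while $F_T=F$ for $|t|\le T$.

The map
\[
v(x,t)=v_0\,e^{-t/A^2}\big(e^{ix_1/A},\dots,e^{ix_n/A}\big)
\]
solves the heat equation. For a small constant $v_0>0$, it embeds $\T^n\times[-1,1]$ in a small ball of $\R^{2n}$, which we regard as part of $\T^{2n}$. Put $\mathbf u=(\hat u,v)$. For a symmetric $2$-tensor $\mathbf g$ on $S^2\times\T^{2n}$, consider the covector field along $\mathbf u$ with components
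\[
\mathcal T(\mathbf g)_p=\pp_i\big(\mathbf g_{pq}(\mathbf u)\,\pp_i\mathbf u^q\big)-\tfrac12\,\pp_p\mathbf g_{qq'}(\mathbf u)\,\pp_i\mathbf u^q\,\pp_i\mathbf u^{q'}-\mathbf g_{pq}(\mathbf u)\,\pp_t\mathbf u^q .
\]
It is linear in $\mathbf g$. When $\mathbf g$ is a metric, $\mathcal T(\mathbf g)=0$ is the harmonic map flow equation for $\mathbf u$. For the product metric $\mathbf g_0$ and $-T\le t<0$, we have $\mathcal T(\mathbf g_0)=\alpha$, where $\alpha=\mathbf g_0((F_T,0),\cdot)$. So it suffices to find a $C^\infty$-small tensor $\mathbf h$ with $\mathcal T(\mathbf h)=-\alpha$.

Since $v$ is an embedding, $\mathbf u(\mathcal K\times\{0\})$ is covered by finitely many target charts $(x,t,x')$ in which $\mathbf u(x,t)=(x,t,0)$ and which contain no other points of the image of $\mathbf u$. These charts do not depend on $T$. By a partition of unity in $x$, we may assume for small $T$ that $\alpha$ is supported in one of them. In that chart,
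\[
\mathcal T(\mathbf h)_p=\sum_i\Big(\pp_{x_i}\mathbf h_{px_i}-\tfrac12\,\pp_p\mathbf h_{x_ix_i}\Big)-\mathbf h_{pt}\qquad\text{at }x'=0 .
\]
Extend the components of $\alpha$ independently of $x'$. With a fixed small $r_0>0$, take
\[
\mathbf h=\chi(x'/r_0)\Big[\alpha\otimes dt+dt\otimes\alpha+\Big(\sum_i\pp_{x_i}\alpha_{x_i}-\alpha_t\Big)dt\otimes dt\Big],
\]
where subscripts on $\alpha$ denote components. Substitution gives $\mathcal T(\mathbf h)=-\alpha$, and $\mathbf h\to0$ in $C^\infty$ as $T\to0$.

Thus $\mathbf g=\mathbf g_0+\mathbf h$ is a metric for small $T$, and $\mathbf u$ is the smooth harmonic map flow on $\T^n\times[-T,0)$ with initial value $\mathbf u(\cdot,-T)$. By (B1) and (B2), its blow-up set is $\Gamma$. \qed

\end{document}
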